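# Baseline zone and convex level set estimation beyond two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex baseline zone or level set is often estimated by optimizing an empirical criterion over all convex sets. Examples are Hartigan's excess mass estimator and the stump fit of Mallik, Banerjee and Woodroofe. In dimension $d\ge3$ the convex sets are not a Donsker class, and for a continuous signal only upper bounds on the error of such estimators have been known. We show that for $d\ge4$ the rescaled empirical process over convex sets has a nonrandom variational limit, a constant multiple of affine surface area. If the signal is $p$-regular at the boundary, the maximal risk of the estimator has exact order $n^{-2/((d+1)(p+1))}$. Thus Polonik's 1995 bound is sharp, and the estimator misses the minimax rate $n^{-2/(4p+d+1)}$ by a power of $n$, even at a single fixed distribution. In three-dimensional regression with symmetric errors, it misses by a power of $\log n$. At a polytopal level set in dimension $d\ge4$, the error has order $n^{-2/((d+1)p+2)}$ and, after rescaling, converges to a deterministic shape.

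## 1. Introduction

Let $Y=\mu(X)+\epsilon$ be a regression model on $[0,1]^d$, and let $S_0$ be an unknown convex body outside which $\mu>0$. We study two problems:

$$
\mu=0\ \text{ on }S_0\quad(\textit{baseline problem}),\qquad \mu<0\ \text{ inside }S_0\quad(\textit{level problem}).
$$

The level problem also arises for a density $f$, with $\mu=\lambda-f$ for a given level $\lambda$. Throughout, $|\mu|$ grows like the $p$-th power of the distance from $\partial S_0$. The applications that motivate these problems are often not planar: brain images are volumes, and a treatment may combine several drugs.

Mallik, Banerjee and Woodroofe (2013) estimate a planar baseline zone by fitting a stump to $p$-values over all convex sets. Their criterion is a relative of the excess mass of Hartigan (1987). They raise the extension to higher dimensions, but their rate theorem needs a convergent entropy integral, which for convex sets forces $d=2$. For the excess mass estimator in dimension $d\ge4$, Polonik (1995) proved the upper bound $t_n$ below, whereas the minimax rate is $t_n^*$ (Tsybakov, 1997):

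$$
t_n=n^{-\frac{2}{(d+1)(p+1)}},\qquad t_n^*=n^{-\frac{2}{4p+d+1}}.\tag{1.1}
$$

For $d=3$ the two agree, but Polonik's bound carries an extra logarithm. To our knowledge, it has remained open whether these gaps are real.

Results on related problems point in both directions. Han (2021) showed that when the signal jumps at $\partial S_0$, minimizing over all convex sets is rate optimal for every $d\ge4$. On the other hand, Birgé and Massart (1993) built function classes on which minimum contrast estimators are suboptimal. Kur, Gao, Guntuboyina and Sen (2024) proved this, with bounds sharp up to logarithms, for least squares estimation of a convex *function* in dimension at least five. The limit theorems of Berthet and Einmahl (2022) for excess mass sets require a Donsker class.

This paper has three main results.

1. **A substitute for Donsker's theorem.** For $d\ge4$, the amount by which a convex set near $K$ can overfit $n$ observations is asymptotically $c_*n^{(d-1)/(d+1)}\operatorname{as}(K)$, where $\operatorname{as}$ is affine surface area (Theorem 1). This holds for every convex body $K$. It gives the exact first-order bias of the empirical excess mass.
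2. **The exact worst-case rate.** For $d\ge4$ the maximal risk has order $t_n$. In the baseline problem no choice of threshold improves it. A gap is already present in three-dimensional regression (Theorem 2).
3. **A limit theorem for the estimator.** At a polytope, each estimated facet bends into a nonrandom shape, the solution of a concave variational problem (Theorem 3).

Affine surface area is known to govern random polytopes (Schütt, 1994) and, in the plane, longest convex chains (Ambrus and Bárány, 2009; Bates and Sen, 2026). Our proof of Theorem 1 combines localization to paraboloids, as in Ludwig and Reitzner (1999), with a superadditive cell problem of the kind used in homogenization (Dal Maso and Modica, 1986). The choice of a polyhedral approximation to a paraboloid as the difficult case in Theorem 2 comes from Kur et al. (2024). Our argument for it is local and loses no logarithms when $d\ge4$.

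Section 2 defines the estimators and Section 3 lists the assumptions. The results are in Section 4, and Section 5 discusses what remains open. The longer proofs are in the Appendix.

## 2. Estimation Procedure

Let $\mathcal S$ be the class of closed convex subsets of $[0,1]^d$, and let $|A|$ denote Lebesgue measure. In both settings below, $\hat S_n$ is any measurable minimizer of $\mathbb M_n$ over $\mathcal S$.

### 2.1 Regression setting

We observe $Y_i=\mu(X_i)+\epsilon_i$ for $i\le n$. The $X_i$ are i.i.d. uniform on the cube. The $\epsilon_i$ are i.i.d. and independent of them, with mean zero and $0<E|\epsilon_1|^3<\infty$. Let $\chi$ be either the identity or the standard normal distribution function $\Phi$, and put

$$
\mathbb M_n(S)=\frac1n\sum_{i=1}^n\{\chi(Y_i)-E\chi(\epsilon_1)-\gamma_n\}1_S(X_i).
$$

In the level problem $\gamma_n=0$. In the baseline problem $\gamma_n\in[0,1]$ is a nonrandom threshold.

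With $\chi=\Phi$ this is the stump criterion of Mallik et al. (2013) with one response per covariate. With $\chi(y)=y$ it is the regression excess mass of Polonik and Wang (2005). We write $h(s)=E\chi(s+\epsilon_1)-E\chi(\epsilon_1)$, so that $h$ is $C^1$, $h(0)=0$ and $0<h'\le1$.

### 2.2 Density setting

We observe i.i.d. $X_i$ with empirical measure $\mathbb P_n$ and with density $f=\lambda-\mu$ on the cube. Any remaining mass lies outside the cube and plays no role. Hartigan's criterion is

$$
\mathbb M_n(S)=\lambda|S|-\mathbb P_n(S).
$$

This is a level problem, and we set $h(s)=s$ and $\gamma_n=0$.

In both settings, $M(S):=E\,\mathbb M_n(S)=\int_Sb$, where $b=h(\mu)-\gamma_n$.

## 3. Notations and Assumptions

Put $D=d-1$ and $\theta=(d-1)/(d+1)$. Then $\theta>1/2$ exactly when $d\ge4$. Let $\rho$ be Euclidean distance, $A^\delta$ the closed $\delta$-neighborhood of $A$, $d_H$ the Hausdorff distance and $\sigma$ surface measure. The letters $c,C$ denote positive constants that do not depend on $n$.

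Fix $p>0$ and $0<C_0\le C_1$. The class $\mathcal F_p$ consists of the continuous $\mu$ that satisfy the following.

1. $S_0$ is a convex body contained in $[1/8,7/8]^d$.
2. Outside $S_0$, $\ C_0\rho(x,\partial S_0)^p\le\mu(x)\le C_1\rho(x,\partial S_0)^p$.
3. On $S_0$, the same bounds hold for $-\mu$ in the level problem, and $\mu=0$ in the baseline problem.

In the density setting we assume $C_1d^{p/2}\le\lambda\le1/2$, so that each such $\mu$ defines a model.

Let $0<s\le1$, and take $\gamma_n=s^p$ in the baseline problem. Since $|(\partial S_0)^\delta|\le C\delta$, splitting at distance $Cs$ from $\partial S_0$ gives

$$
M(S)-M(S_0)\ge cs^p|S\triangle S_0|-Cs^{p+1}.\tag{3.1}
$$

The affine surface area of a convex body is $\operatorname{as}(K)=\int_{\partial K}\kappa^{1/(d+1)}d\sigma$, where $\kappa$ is the almost everywhere defined Gauss curvature. It is set to zero when $K$ has no interior. The graph of a convex or concave function $u$ over $\Omega\subset\mathbb R^D$ contributes

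$$
\operatorname{as}(u,\Omega)=\int_\Omega|\det\nabla^2u|^{1/(d+1)},
$$

where $\nabla^2u$ is the Hessian in Alexandrov's almost everywhere second-order expansion.

We use three standard facts.

- The functional $\operatorname{as}$ is upper semicontinuous in $d_H$, and $\operatorname{as}(K)\le C|K|^\theta$ (Lutwak, 1991; Schneider, 2014, Section 10.5).
- The class $\mathcal S$ has a $\delta$-net in $d_H$ of log-cardinality at most $C\delta^{-D/2}$ (Bronshtein, 1976).
- If $S$ is a convex body and $K$ is a closed convex subset of a fixed bounded set, then
$$
K\triangle S\subset(\partial S)^\delta\quad\text{for }\delta=C_S|K\triangle S|^{1/d}.\tag{3.2}
$$

For a signed measure $V$ and a Borel set $A$, put

$$
\|V\|_A=\sup_{K\text{ closed convex}}|V(K\cap A)|,\qquad H(A)=\inf\sum_j|B_j|^\theta .
$$

The infimum is over countable covers of $A$, up to a null set, by convex bodies $B_j$. All suprema below are over $\sigma$-compact families on which the processes are jointly Borel. They are therefore universally measurable, and near-maximizers can be selected measurably.

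## 4. Limit Theory and Rate of Convergence

### 4.1 The empirical process over convex sets

Let $\nu$ be the law of $E\chi(\epsilon_1)-\chi(\epsilon_1)$ in the regression setting, and let $\nu=\lambda\delta_1$ in the density setting. For real $n>0$, let $\{(x_i,z_i)\}$ be a Poisson process on $\mathbb R^d\times\mathbb R$ with intensity $n\,dx\,\nu(dz)$, and define

$$
W_n(A)=\sum_{x_i\in A}z_i-n|A|\int z\,d\nu .
$$

**Lemma 1.** *On a suitable probability space,*
$$
n\mathbb M_n(A)=n\int_Ab-W_n(A)+R_n(A),\qquad A\subset[0,1]^d,
$$
*and the following hold with $\omega(A)=\gamma_n+\sup_A|\mu|$.*

*(a) The total variation satisfies $E|n\mathbb M_n+W_n|(A)\le C(n\omega(A)+\sqrt n)|A|$.*

*(b) If $d\ge4$, then*
$$
E\|W_n\|_A\le Cn^\theta H(A),\qquad E\|R_n\|_A\le C\big(\omega(A)^\theta+n^{1/2-\theta}\big)n^\theta H(A).
$$
*The first bound holds for every bounded $A\subset\mathbb R^d$. If $d=3$ and $n\ge2$, both hold in the cube with an extra factor $\log n$.*

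*(c) For any family of functions with $|g|\le1_A$, $\ \operatorname{Var}\sup_g\int g\,dW_n\le Cn|A|$.*

The proof is in Section A.1. Minimizing $\mathbb M_n$ thus rewards large values of $W_n$, and the next theorem identifies that reward.

**Theorem 1.** *Let $d\ge4$. There is a constant $c_*=c_*(d,\nu)\in(0,\infty)$ with the following properties.*

*(a) For every $d_H$-compact family $\mathcal C$ of compact convex sets and every continuous $\Gamma:\mathcal C\to\mathbb R$,*
$$
\sup_{K\in\mathcal C}\{n^{-\theta}W_n(K)-\Gamma(K)\}\le\sup_{K\in\mathcal C}\{c_*\operatorname{as}(K)-\Gamma(K)\}+o_P(1).
$$

*(b) Let $K$ be a convex body, and let $\delta_n\to0$ with $n^{2/(d+1)}\delta_n\to\infty$. There are random convex bodies $K_n\subset K$ with $K\setminus K_n\subset(\partial K)^{\delta_n}$ and*
$$
n^{-\theta}W_n(K_n)\ge c_*\operatorname{as}(K)-o_P(1).
$$

The proof is in Sections A.2 and A.3.

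**Remark 1.** Take $\nu=\delta_1$, $\mathcal C=\mathcal S\setminus\{\emptyset\}$ and $\Gamma=0$. Passing to a fixed sample size changes $O_P(\sqrt n)$ points. Hence, for a uniform sample in dimension $d\ge4$,
$$
n^{2/(d+1)}\sup_{K\in\mathcal S}\{\mathbb P_n(K)-|K|\}\ \xrightarrow{P}\ c_*\max_{K\in\mathcal S}\operatorname{as}(K).
$$
The order of this supremum was known (Dudley, 1982; Han, 2021). We are not aware of an earlier proof that it has a limit.

**Corollary 1.** *In the level problem with $d\ge4$, for every fixed $\mu\in\mathcal F_p$,*
$$
n^{2/(d+1)}\{M(S_0)-\mathbb M_n(\hat S_n)\}\xrightarrow{P}c_*\operatorname{as}(S_0),\qquad|\hat S_n\triangle S_0|=o_P(t_n).
$$

*Proof.* Since $\mathbb M_n(\hat S_n)\le\mathbb M_n(S_0)$, Lemma 1(b) gives

$$
E\{M(\hat S_n)-M(S_0)\}\le Cn^{\theta-1}=Ct_n^{p+1}.\tag{4.1}
$$

By (3.1) and (3.2), $d_H(\hat S_n,S_0)\to0$ in probability.

On any shrinking neighborhood of $\partial S_0$ we have $\omega\to0$. Also, $R_n(S_0)=O_P(\sqrt n)$. So, uniformly over $S$ in a shrinking $d_H$-ball around $S_0$,

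$$
n^{1-\theta}\{M(S_0)-\mathbb M_n(S)\}=n^{-\theta}W_n(S)-n^{1-\theta}\{M(S)-M(S_0)\}+o_P(1).
$$

Theorem 1(a) and upper semicontinuity give $n^{-\theta}W_n(\hat S_n)\le c_*\operatorname{as}(S_0)+o_P(1)$.

Now apply Theorem 1(b) with $\delta_n=o(t_n)$. Then $M(K_n)-M(S_0)\le C\delta_n^{p+1}=o(n^{\theta-1})$. So the left side of the last display is at least $c_*\operatorname{as}(S_0)-o_P(1)$ at $K_n$, and hence also at $\hat S_n$.

This proves the first claim and shows that $M(\hat S_n)-M(S_0)=o_P(t_n^{p+1})$. The second claim follows from (3.1) with $s=\varepsilon t_n$ and $\varepsilon\to0$. □

### 4.2 Worst-case rate

Write $\mathcal R_n(\mu)=E|\hat S_n\triangle S_0|$, and recall the rates in (1.1).

**Theorem 2.** *The following hold for all large $n$. In the baseline problem, the lower bounds hold for every choice of $\gamma_n$, and the upper bound in (a) holds for $\gamma_n=t_n^p$.*

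*(a) If $d\ge4$, then $\ ct_n\le\sup_{\mathcal F_p}\mathcal R_n(\mu)\le Ct_n$.*

*(b) If $d\ge4$, there is one $\mu\in\mathcal F_p$, not depending on $n$, with $\ \mathcal R_n(\mu)\ge ct_n(\log n)^{-2D}$.*

*(c) If $d=3$, in the regression setting with symmetric errors, $\ \sup_{\mathcal F_p}\mathcal R_n(\mu)\ge t_n^*(\log n)^\beta$ for each $\beta<1/(2p+2)$.*

*(d) For every $d\ge3$, some estimator has maximal risk at most $Ct_n^*$ over $\mathcal F_p$.*

The lower bounds use the following bodies. Place the origin at the center of the cube, write points as $(x,y)\in\mathbb R^D\times\mathbb R$, and let $\alpha=1/(4D)$. Let $\mathcal T\subset[-\alpha,\alpha]$ be a closed set of knots containing $\pm\alpha$. Let $g(s)=s^2$ on $\mathcal T$, with $g$ affine between knots, and define

$$
S_{\mathcal T}=\Big\{(x,y):\|x\|_\infty\le\alpha,\ \sum_jg(x_j)\le y\le\tfrac14\Big\}.
$$

Let $\mu_{\mathcal T}\in\mathcal F_p$ have $S_0=S_{\mathcal T}$ and $|\mu_{\mathcal T}|=C_0\rho(\cdot,\partial S_0)^p$ wherever it is not required to vanish.

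Call $x^0$ a *vertex of mesh $r$* if $x^0_j-r,\ x^0_j,\ x^0_j+r$ are consecutive knots for each $j$. The affine map

$$
T(z,y)=\big(x^0+rz,\ |x^0|^2+2r\langle x^0,z\rangle+r^2y\big)
$$

has Jacobian $r^{d+1}$. In the window $Z=(-\frac12,\frac12)^D\times(-1,1)$, the set $T^{-1}S_{\mathcal T}$ coincides with the cone $V=\{y\ge\|z\|_1\}$. Distinct vertices of mesh $r$ have disjoint windows $T(Z)$.

**Lemma 2.** *Let $\psi_m=m^\theta$ if $d\ge4$. In the setting of Theorem 2(c), let $\psi_m=\sqrt m(\log m)^{\beta'}$ with $0<\beta'<1/2$. There are $c_1,\varepsilon,m_0>0$ such that the following holds under $\mu_{\mathcal T}$ at any vertex of mesh $r$. If $m=nr^{d+1}\ge m_0$ and*
$$
m(r^{2p}+\gamma_n+n^{-1/2})\le c_1\psi_m,\tag{4.2}
$$
*then $|(\hat S_n\triangle S_0)\cap T(Z)|>\varepsilon r^{d+1}$ with probability at least $1/2$.*

The proof is in Section A.4. The idea is that a set close to the cone can be improved by rounding off its tip.

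*Proof of Theorem 2.* The upper bound in (a) follows from (3.1) with $s=t_n$ and from (4.1), which holds in both problems.

*Small thresholds, $d\ge4$.* Suppose that $\gamma_n\le C_2t_n^p$, with $C_2$ to be fixed in the next step. We have $m^{1-\theta}=r^2/t_n^{p+1}$ and $n^{-1/2}\le t_n^p$. So (4.2) holds when $r^2\asymp c_2t_n$ with $c_2$ small, and then $m\to\infty$.

Equally spaced knots give at least $cr^{-D}$ vertices of mesh $r$. Summing Lemma 2 over them gives $\mathcal R_n\ge cr^2\ge ct_n$.

For (b), choose disjoint intervals $I_k$, $k\ge k_0$, of length of order $k^{-2}$. Let $\mathcal T$ be a grid of mesh $2^{-k}$ on $I_k$. There are at least $c(2^k/k^2)^D$ vertices of mesh $r=2^{-k}$. Choosing $k$ with $4^{-k}\asymp c_2t_n$ gives $\mathcal R_n\ge ct_nk^{-2D}$, and $k\asymp\log n$.

*Large thresholds, $d\ge4$.* These occur only in the baseline problem. Let $s=c\gamma_n^{1/p}$, with $c$ so small that $s\le1/8$ and $b\le-\gamma_n/2$ on $S_0^s$. Everywhere $b\ge-\gamma_n$, with equality on $S_0$, and $|S_0^s\setminus S_0|\ge cs$.

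Hence, for a small constant $c'$, the event $|\hat S_n\triangle S_0|\le c's$ implies $M(\hat S_n)-M(S_0^s)\ge c\gamma_ns$. Since $\mathbb M_n(\hat S_n)\le\mathbb M_n(S_0^s)$, it also implies

$$
\|W_n\|_A+\|R_n\|_A\ge cns^{p+1}\tag{4.3}
$$

for any $A\supset\hat S_n\triangle S_0^s$. Take $A$ to be the cube. By Markov's inequality, (4.3) has probability at most $1/2$ when $\gamma_n\ge C_2t_n^p$ with $C_2$ large. So $\mathcal R_n\ge c's/2\ge ct_n$ for every $\mu_{\mathcal T}$. This completes (a) and (b).

*Part (c).* Let $t=t_n^*(\log n)^\beta$ with $0<\beta(p+1)<\beta'<1/2$.

If $\gamma_n\le t^p$, take equally spaced knots with $r^2\asymp t$. Then $\log m\asymp\log n$ and $\sqrt m\,t^p\asymp(\log n)^{\beta(p+1)}$. So (4.2) holds, and $\mathcal R_n\ge ct$.

If $\gamma_n>t^p$, take $S_0$ to be a fixed cube and repeat the large-threshold argument. By (3.2) we may use $A=(\partial S_0)^{Cs^{1/3}}$, for which $H(A)\le Cs^{1/6}$. The probability of (4.3) is then at most $Cs^{1/6}\log n/(\sqrt n\,s^{p+1})$. This tends to zero uniformly over $s\ge ct$, so again $\mathcal R_n\ge ct$.

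The constant $c$ is absorbed by increasing $\beta$ slightly.

*Part (d).* We use the usual sieve (see Mammen and Tsybakov, 1999). Put $s=t_n^*$, take $\chi=\Phi$ in regression and $\gamma_n=s^p$ in the baseline problem, and minimize $\mathbb M_n$ over an $s$-net of $\mathcal S$.

The net contains a set $S^*$ with $|S^*\triangle S_0|\le Cs$ and $M(S^*)-M(S_0)\le Cs^{p+1}$. If $|S\triangle S_0|\ge C's$ with $C'$ large, then (3.1) gives $M(S)-M(S^*)\ge cs^p|S\triangle S^*|$. Bernstein's inequality then gives

$$
P\{\mathbb M_n(S)\le\mathbb M_n(S^*)\}\le\exp(-cC'ns^{2p+1})=\exp(-cC's^{-D/2}).
$$

A union bound over the net finishes the proof. □

### 4.3 The limit shape at a polytope

Consider the level problem with $S_0$ a polytope. For a facet $F$ with outer unit normal $e_F$, assume that

$$
\frac{\mu(x+ye_F)}{\operatorname{sgn}(y)|y|^p}\to a(x)\qquad\text{as }y\to0
$$

for each $x$ in the relative interior $F^\circ$. Necessarily $C_0\le a\le C_1$. Define

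$$
s_n=n^{-\frac2{(d+1)p+2}},\qquad\hat v_F(x)=s_n^{-1}\sup\{y:x+ye_F\in\hat S_n\}.
$$

For concave $v$ on $F^\circ$, put

$$
J_F(v)=c_*\int_F\det(-\nabla^2v)^{1/(d+1)}-\frac{h'(0)}{p+1}\int_Fa\,|v|^{p+1}.
$$

**Theorem 3.** *Let $d\ge4$. Each $J_F$ has a unique maximizer $v_F$, and $v_F\not\equiv0$. Moreover, $\hat v_F\to v_F$ in probability, uniformly on compact subsets of $F^\circ$, and*
$$
s_n^{-1}|\hat S_n\triangle S_0|\ \xrightarrow{P}\ \sum_F\int_F|v_F|\in(0,\infty).
$$

The proof is in Section A.5.

**Remark 2.** The rescaled error is asymptotically pure bias. For $p=1$ its order is $n^{-2/(d+3)}$, which is slower than the cube-root rate of Berthet and Einmahl (2022) for finite-dimensional classes. For $p>(d-1)/(d-3)$ we have $s_n/t_n^*\to\infty$. The estimator is then slower than the minimax rate even when $S_0$ is a cube.

## 5. Discussion

*Jumps and replicates.* Formally, $t_n=t_n^*$ at $p=0$, in agreement with Han (2021). A jump charges a fixed price per unit of misplaced volume. A continuous signal charges almost nothing near $\partial S_0$, so the estimator can move far enough to gain curvature. Theorem 2 concerns one response per covariate. It does not cover dose–response designs in which the number of replicates grows.

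*Three dimensions.* The proof of Theorem 2(a) gives the upper bound $Ct_n^*(\log n)^{1/(p+1)}$ for $d=3$, with a suitable threshold in the baseline problem. We have not determined the exact power of the logarithm. Our lower bound uses the symmetry of $\nu$, so it does not cover the density setting when $d=3$.

*Smooth boundaries.* For a fixed smooth level set, Corollary 1 gives only $o_P(t_n)$. The exact rate would seem to require a quantitative form of Theorem 1, which we leave open. We also have no closed form for $c_*$.

## Appendix A. Proofs

### A.1 Proof of Lemma 1

For $k$ uniform points in the cube, Han (2021, Section 2) and Bronshtein's entropy bound give

$$
E\sup_{K\in\mathcal S}k\big|\mathbb P_k(K)-|K|\big|\le Ck^\theta\qquad(d\ge4),
$$

and the bound $C\sqrt k\log(k+1)$ for $d=3$. By desymmetrization the same bounds hold for the Rademacher sums. By Jensen's inequality they also hold for a Poisson number of points.

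Let $U$ be a compensated sum over a marked Poisson process on $A$. Suppose that its points with $|z|>s$ have spatial intensity at most $n\,q(s)$. We claim that for $d\ge4$,

$$
E\|U\|_A\le Cn^\theta H(A)\int_0^\infty q(s)^\theta ds.\tag{A.1}
$$

To see this, split $A$ into disjoint pieces lying in convex bodies $B_j$. By John's theorem, each $B_j$ lies in a parallelepiped of volume at most $C|B_j|$. Symmetrize, and write $|z|=\int_0^\infty1(|z|>s)\,ds$. For each $s$, complete the points to a homogeneous process on the parallelepiped. Adding independently signed points only increases the expected supremum. Affine invariance now gives the bound $C(nq(s)|B_j|)^\theta$, and (A.1) follows. For $d=3$ the same argument gives an extra factor $\log n$.

For $W_n$ we can take $q(s)=C\min(1,s^{-3})$, which proves the first bound in (b).

Next, replace the sample size by an independent Poisson variable $N$ with mean $n$. This changes $n\mathbb M_n$ by a measure whose expected total variation on $A$ is at most $C\sqrt n|A|\le C\sqrt nH(A)$.

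In regression, build $W_n$ on the cube from $(X_i,\epsilon_i)_{i\le N}$. What remains of $n\mathbb M_n+W_n$ is a Poisson sum with marks $\chi(Y_i)-\chi(\epsilon_i)-\gamma_n$. These are bounded by $\omega(A)$ on $A$, and the sum has mean measure $nb\,dx$.

In the density setting, couple the Poisson processes of intensities $nf$ and $n\lambda$. They can be made to differ by two Poisson processes of intensity at most $n|\mu|$.

In both cases (a) is immediate, and the second bound in (b) follows from (A.1).

Part (c) is the Poincaré inequality for Poisson functionals (Last and Penrose, 2017, Chapter 18), since adding a point $(x,z)$ changes the supremum by at most $|z|1_A(x)$. □

### A.2 The cell problem

For a bounded function $v$ on $\Omega\subset\mathbb R^D$, write

$$
W_n[v;\Omega]=W_n\{x\in\Omega,\ v(x)\le y<0\}-W_n\{x\in\Omega,\ 0\le y<v(x)\}.
$$

Differences of this quantity are differences of $W_n$ between epigraphs over $\Omega$. We use two principles.

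**(S)** Subtracting a fixed bounded function $u$ from all members of a class does not change $E\sup_vW_n[v;\Omega]$. Indeed, the shear $(x,y)\mapsto(x,y-u(x))$ preserves the law of $W_n$, and $EW_n[u;\Omega]=0$.

**(E)** If each member of a class on $\Omega$ extends to a member of a class on $\Omega'\supset\Omega$, then the second class has the larger expected supremum. Indeed, select a near-maximizer using only the points above $\Omega$. Its extension contributes mean zero above $\Omega'\setminus\Omega$.

Let $G$ be positive definite, let $q_G(x)=x^{\top}Gx/2$, and let $\Omega$ be bounded, open and convex. Define

$$
\mathcal V(G,\Omega)=\{\varphi:\ \varphi=0\text{ off }\Omega,\ q_G+\varphi\text{ convex on }\mathbb R^D\},
$$
$$
\Psi_n(G,\Omega)=E\sup_{\varphi\in\mathcal V(G,\Omega)}W_n[\varphi;\Omega]\ \ge0 .
$$

Comparison with chords and tangents along lines gives $|\varphi|\le\|G\|\operatorname{diam}(\Omega)^2$.

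Suppose that $\Omega_i\subset\Omega$ are finitely many disjoint sets of this kind and that $\varphi_i\in\mathcal V(G,\Omega_i)$. Then $\sum_i\varphi_i\in\mathcal V(G,\Omega)$. Indeed, along a line with direction $e$, the measure $\varphi_i''$ is at least $-e^{\top}Ge$ times Lebesgue measure restricted to $\Omega_i$. Therefore

$$
\Psi_n(G,\Omega)\ge\sum_i\Psi_n(G,\Omega_i).\tag{A.2}
$$

Affine changes of variables give

$$
\Psi_n(G,x+r\Omega)=\Psi_{nr^{d+1}}(G,\Omega),\qquad\Psi_n(G,\Omega)=\Psi_{n/\sqrt{\det G}}(I,G^{1/2}\Omega).\tag{A.3}
$$

Now let $d\ge4$, and put $c_*=\sup_LL^{-D}\Psi_1(I,(0,L)^D)$.

This constant is finite. The graphs of $q_I+\varphi$ over $(0,L)^D$ lie in a box of volume $CL^{d+1}$, so (S) and Lemma 1(b) bound $\Psi_1$ by $CL^D$.

It is also positive. For a small smooth bump $\varphi$, the variable $W_1[\varphi;\Omega]$ is centered and nondegenerate, so $E\max(0,W_1[\varphi;\Omega])>0$.

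Packing $L\Omega$ with cubes of a fixed size and using (A.2) gives $\liminf L^{-D}\Psi_1(I,L\Omega)\ge c_*|\Omega|$. For the reverse inequality, enclose $L\Omega$ in a cube, pack the complement in the same way, and use (A.2) again. With (A.3), this yields

$$
n^{-\theta}\Psi_n(G,\Omega)\to c_*(\det G)^{1/(d+1)}|\Omega|.\tag{A.4}
$$

### A.3 Proof of Theorem 1

Given $\eta\in(0,1)$ and an open cube $Q$ of side $r$, let $Q'$ be the concentric closed cube of side $(1-\eta)r$. Let $\zeta$ be a smooth function with values in $[0,1]$ and compact support in $Q$, such that $\zeta=1$ on $Q'$ and $\|\nabla^2\zeta\|\le C(\eta r)^{-2}$.

**Lemma 3.** *Let $u$ be convex on an open convex set, and let $\Omega$ be an open set with compact closure in it. For $\delta_n$ as in Theorem 1(b), there are random convex functions $v_n$ with $u\le v_n\le u+\delta_n$, with $v_n=u$ off $\Omega$, and with*
$$
n^{-\theta}\big(W_n[v_n;\Omega]-W_n[u;\Omega]\big)\ge c_*\operatorname{as}(u,\Omega)-o_P(1).
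$$

*Proof.* Put $r=\sqrt{\delta_n}$, so that $nr^{d+1}\to\infty$. Let $Q$ be the cube of side $r$ centered at $x$. If $\bar Q\subset\Omega$, define

$$
g_n(x)=n^{-\theta}r^{-D}E\sup_v\big(W_n[v;Q]-W_n[u;Q]\big).
$$

The supremum is over convex $v$ with $0\le v-u\le\delta_n$ and with $v-u$ compactly supported in $Q$. Otherwise set $g_n(x)=0$.

Convexity is a local property, so such modifications on disjoint cubes can be made simultaneously. Averaging over translates of a grid shows that the expected supremum over all admissible $v_n$ is at least $n^\theta\int g_n$. By Fatou's lemma and Lemma 1(c), it suffices to prove

$$
\liminf_n g_n(x)\ge c_*(\det G)^{1/(d+1)}
$$

at each $x\in\Omega$ where $u$ has a Taylor polynomial $u_x$ with positive definite Hessian $G$.

Fix $\eta$. Choose $\varepsilon<1/5$ so small that $q_{\eta G}+5\varepsilon r^2\zeta$ is convex. For large $n$ we have $|u-u_x|\le\varepsilon r^2$ on $Q$.

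Divide $Q'$ into $k^D$ equal cubes $Q_i$, and let $\varphi=\sum_i\varphi_i$ with $\varphi_i\in\mathcal V((1-\eta)G,Q_i)$. Fix $k$ so large that always $|\varphi|\le\varepsilon r^2$. On $Q$, put

$$
v=\max\{u,\ u_x+\varepsilon r^2(5\zeta-2)+\varphi\}.
$$

This function is convex, equals $u$ near $\partial Q$, and satisfies $v-u\le5\varepsilon r^2$. On $Q'$ it is a fixed function plus $\varphi$, and off $Q'$ it does not depend on $\varphi$.

By (S), $n^\theta r^Dg_n(x)\ge k^D\Psi_n((1-\eta)G,Q_1)$. Apply (A.3) and (A.4), and let $\eta\to0$. □

**Lemma 4.** *Let $K$ be a convex body, and let $\Theta\subset\partial K$ be compact with $\sigma(\Theta)\le s\le1$, where $s>0$. Then $\limsup_{\delta\to0}H(\Theta^\delta)\le C_Ks^{1-\theta}$.*

*Proof.* We adapt the covering of Dudley (1974). Let $\pi:\partial(K^s)\to\partial K$ be the nearest point map. It is onto and 1-Lipschitz, so

$$
\sigma(\pi^{-1}\Theta)\le\sigma(\Theta)+\sigma(\partial K^s)-\sigma(\partial K)\le C_Ks.
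$$

For small $r$, the compact set $\pi^{-1}\Theta$ therefore has an $r$-net $\{z_i\}$ with at most $C_Ksr^{-D}$ points.

Write $e(z)=(z-\pi z)/s$, which is an outer normal of $K$ at $\pi z$. If $|z-z_i|\le r$, then $|\pi z-\pi z_i|\le r$ and

$$
0\le\langle\pi z_i-\pi z,\ e(z_i)\rangle\le\langle\pi z_i-\pi z,\ e(z_i)-e(z)\rangle\le2r^2/s.
$$

So $\Theta^{r^2}$ is covered by $C_Ksr^{-D}$ cylinders, each of volume at most $Cr^{d+1}/s$. Since $(d+1)\theta=D$, the claim follows. □

*Proof of Theorem 1.* Let $K$ be a convex body. Choose the vertical direction so that the boundary points with a vertical supporting hyperplane have zero area. By Fubini's theorem almost every direction will do.

Over the interior $\Omega_0$ of its projection, $K$ lies between a convex function $u_1$ and a concave function $u_2$, and

$$
\operatorname{as}(K)=\operatorname{as}(u_1,\Omega_0)+\operatorname{as}(u_2,\Omega_0).
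$$

For (b), apply Lemma 3 to $u_1$ and $-u_2$, and let $\Omega$ increase slowly to $\Omega_0$. Note that $W_n(K)=O_P(\sqrt n)=o_P(n^\theta)$.

For (a), by Lemma 1(c) and a finite cover of $\mathcal C$, it suffices to prove

$$
\lim_{\delta\to0}\limsup_n\ n^{-\theta}E\sup_{d_H(K',K)\le\delta}W_n(K')\le c_*\operatorname{as}(K)\tag{A.5}
$$

for each compact convex $K$. If $K$ has no interior, this follows from $H(K^\delta)\le C\delta^\theta$. So let $K$ be a body, and fix $\eta$.

Let $x\in\Omega_0$ be a point at which $u=u_1$ has a second-order Taylor polynomial $u_x$, and which is a Lebesgue point of $(\det\nabla^2u)^{1/(d+1)}$. Almost every point qualifies. Choose a positive definite $G\ge\nabla^2u(x)$ with

$$
(\det G)^{1/(d+1)}\le(\det\nabla^2u(x))^{1/(d+1)}+\eta .
$$

Choose $\varepsilon$ so that $q_G-6\varepsilon r^2\zeta$ is convex. For every small enough cube $Q$ centered at $x$, we have $|u-u_x|\le\varepsilon r^2$ on $Q$, and

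$$
(\det G)^{1/(d+1)}|Q|\le\operatorname{as}(u,Q)+2\eta|Q|.\tag{A.6}
$$

If $v$ is convex on $Q$ and $|v-u|\le\varepsilon r^2$, put

$$
\varphi=\max\{v-u_x-3\varepsilon r^2,\ -6\varepsilon r^2\zeta\}.
$$

This function vanishes near $\partial Q$, belongs to $\mathcal V(G,Q)$, and equals $v-u_x-3\varepsilon r^2$ on $Q'$. By (S) and (E),

$$
E\sup_vW_n[v;Q']\le\Psi_n(G,Q).\tag{A.7}
$$

By Vitali's theorem, finitely many disjoint cubes of this kind, with closures in $\Omega_0$, cover $\Omega_0$ up to measure $\eta$. Do the same for $-u_2$. Let $\Theta$ be the part of $\partial K$ that is not on the corresponding graphs over the interiors of the cubes $Q'$. It is compact, and $\sigma(\Theta)\to0$ as $\eta\to0$.

As $\delta\to0$, the boundary functions of $K'$ converge to those of $K$ uniformly on these cubes. The remaining part of $K'\triangle K$ is confined to a fixed set within distance $o(1)$ of $\Theta$.

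Bound the graph pieces by (A.7), (A.4) and (A.6). Bound the remainder by Lemmas 1(b) and 4. The left side of (A.5) is then at most $c_*\operatorname{as}(K)$ plus a term that tends to zero with $\eta$. □

### A.4 Proof of Lemma 2

Let $a_0=1/(64D)$, $Q_0=(-a_0,a_0)^D$ and $\Psi_m=\Psi_m(I,Q_0)$. We first show that, for large $m$ and convex $B$ of small volume,

$$
\Psi_m\ge c\psi_m,\qquad E\|W_m\|_B\le C|B|^\theta\Psi_m.\tag{A.8}
$$

For $d\ge4$ this follows from (A.4) and Lemma 1(b).

*Proof of (A.8) for $d=3$.* Here $\nu$ is symmetric. Put $\phi(m)=E\|W_m\|_{[0,1]^3}$.

Dudley (1982) showed that for uniform points in $[0,1]^3$ and each $\beta'<1/2$, with probability tending to one,
$$
\sup_{K\in\mathcal S}\sqrt k\,\big|\mathbb P_k(K)-|K|\big|\ge(\log k)^{\beta'}.
$$
Discard the marks of small modulus and contract the others to $\pm c$. This turns $W_m$ into a multiple of the difference of two independent Poisson processes, without increasing $\phi$. Averaging out one of them and applying Dudley's bound gives $\phi(m)\ge c\psi_m$.

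Next we show that $\phi(m)\le C\Psi_{Cm}$. For a closed convex set $K$ and a direction $e$,

$$
1_K=1_{K+\mathbb R_+e}+1_{K-\mathbb R_+e}-1_{K+\mathbb Re}.
$$

Applying this along the three axes writes $1_K$ as a signed sum of 27 indicators of convex sets, each stable under addition of an orthant. Take the diagonal of that orthant as the vertical direction. On the cube, such a set agrees with the epigraph of a convex function $v$ on $\mathbb R^2$ for which the Lipschitz constant and $|v(0)|$ are bounded by an absolute constant.

By symmetry of $\nu$, we may drop absolute values at the cost of a factor 2. By independence, we may replace the cube by a fixed vertical cylinder containing it and these graphs. Rescale the horizontal and vertical coordinates by fixed factors. This gives

$$
\phi(m)\le C\,E\sup_vW_{Cm}\big[v;\{|x|\le a_0/4\}\big],
$$

where $v$ ranges over convex functions with $|v(x)|\le\varepsilon'(1+|x|)$, and $\varepsilon'$ is as small as we please.

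The function $\max(v+a_0^2/8-q_I,\,0)$ lies in $\mathcal V(I,Q_0)$ and equals its first argument on that disc. So (S) and (E) give $\phi(m)\le C\Psi_{Cm}$, and the first half of (A.8) follows.

Finally, $\Psi_m$ increases with $m$ by Jensen's inequality, and (A.2) and (A.3) give $\Psi_m\ge k^2\Psi_{m/k^4}$ for integers $k$. Hence

$$
E\|W_m\|_B\le\phi(Cm|B|)\le C\Psi_{C'm|B|}\le C|B|^{1/2}\Psi_m,
$$

which proves (A.8).

*Rounding the tip.* Work in the coordinates $(z,y)$. There $W_n$ becomes a copy of $W_m$, and we write $K=T^{-1}\hat S_n$. For $\eta<1/100$, let

$$
Z'=\{\|z\|_1\le\tfrac14,\ |y|\le\tfrac14\},\qquad\Sigma=\{(z,y)\in Z':\big|y-\|z\|_1\big|\le\eta\}.
$$

Let $\mathcal E$ be the event $|(K\triangle V)\cap Z|\le\varepsilon$. By (3.2), we can choose $\varepsilon=\varepsilon(\eta)$ so that $(K\triangle V)\cap Z'\subset\Sigma$ on $\mathcal E$.

Let $\ell(s)=s^2/2$ for $|s|\le1/4$, continued linearly with slopes $\pm1/4$. For $\varphi\in\mathcal V(I,Q_0)$, put

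$$
w_0(z)=\tfrac1{16}+\sum_j\ell(z_j),\qquad w=w_0+\varphi .
$$

Then $|\varphi|\le1/64$, the function $w$ is convex, and $w>\|z\|_1$ on $Q_0$. Also $w<\bar w:=\frac1{12}+\frac14\|z\|_1$ everywhere.

On $\mathcal E$, the set $B_w=K\setminus\operatorname{epi}w$ lies in $Z'$. Suppose otherwise, and join the point $(0,2\eta)\in K$ to a point of $B_w\setminus Z'$. This segment stays in $K\cap\{y<\bar w\}$. It leaves $Z'$ at a point where either $y=-1/4$, or $\|z\|_1=1/4$ and $y<7/48$. Such a point belongs to neither $V$ nor $\Sigma$, so it is not in $K$, a contradiction. The same argument shows that $V\setminus\operatorname{epi}w\subset Z'$.

The set $K\cap\operatorname{epi}w$ is a competitor for $\hat S_n$, so $\mathbb M_n(TB_w)\le0$. This gives

$$
-W_m(B_w)\le\Xi:=|n\mathbb M_n+W_n|(TZ).
$$

The sets $B_w$ and $V\setminus\operatorname{epi}w$ agree off $\Sigma$, and each is a difference of two convex sets. Therefore, on $\mathcal E$,

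$$
\sup_\varphi\big(W_m[w;Q_0]-W_m[w_0;Q_0]\big)\le|W_m(V\setminus\operatorname{epi}w_0)|+4\|W_m\|_\Sigma+\Xi .
$$

The left side has mean $\Psi_m$ and variance $O(m)=o(\Psi_m^2)$.

On the right, $\Sigma$ is a union of $2^D$ convex slabs of volume $O(\eta)$, and $\omega(TZ)\le\gamma_n+Cr^{2p}$. By (A.8), Lemma 1(a) and (4.2), the right side has mean at most $C\sqrt m+C(\eta^\theta+c_1)\Psi_m$.

Choose $\eta$ and $c_1$ small and $m_0$ large, so that this mean is at most $\Psi_m/8$. The inequalities of Chebyshev and Markov then give $P(\mathcal E)\le1/2$. □

### A.5 Proof of Theorem 3

In this section constants may depend on $S_0$. Write
$$
\Lambda(K)=M(K)-M(S_0)\ge c\int_{K\triangle S_0}\rho(\cdot,\partial S_0)^p,
$$
and put $m=ns_n$. Then $m\to\infty$ and $m^\theta=ns_n^{p+1}$.

**Step 1: an envelope.** We use a dyadic version of Macbeath regions (see Bárány and Larman, 1988). Write a facet as $F=\{\ell_1\ge0,\dots,\ell_k\ge0\}$, where the $\ell_j$ are affine on its hyperplane and $\ell_j\le1$ on $F$. For $i\in\mathbb N_0^k$, define the convex cell

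$$
B_i=\{x\in F:\ 2^{-i_j-1}<\ell_j(x)\le2^{-i_j}\text{ for all }j\}.
$$

We discard the null cells. If $x\in B_i$, then $x+B_i-B_i\subset F$. Since $|B_i|\le C2^{-\max_ji_j}$, the series $\sum_i|B_i|^\beta$ converges for every $\beta>0$.

Let $w=|B_i|^{-1/(p+1)}$ on $B_i$, and let $F_L=\{\min_j\ell_j\ge2^{-L}\}$.

Suppose that $K\in\mathcal S$ and $\Lambda(K)\le s^{p+1}$, with $s$ small. Let $z\in S_0\setminus K$ have distance $y>0$ from $\partial S_0$. Then $z=x-ye_F$ for some facet $F$ and some $x\in F^\circ$, say $x\in B_i$.

The ball of radius $y/2$ around $x-\frac32ye_F$ lies in $S_0$, and $z=\frac23(x-\frac32ye_F)+\frac13x$. By convexity, the set

$$
z+\tfrac13(B_i-B_i)+\{u:|u|\le y/6\}
$$

lies in $S_0$ at distance at least $y/6$ from the boundary. It is symmetric about $z$, so at least half of it is outside $K$. Thus $\Lambda(K)\ge cy^p\max(|B_i|y,\ y^d)$, which gives

$$
y\le Cs\,w(x),\qquad y\le Cs^{(p+1)/(p+d)}.\tag{A.9}
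$$

In particular, $K$ contains a fixed disc of $F$ shifted inward by $Cs$. Suppose that $K$ also contains a point at height $y\ge C's$ above the hyperplane of $F$. The cone joining this point to the disc has volume at least $cy$ above height $y/2$. So $cy^{p+1}\le s^{p+1}$, and hence $K\subset S_0^{Cs}$.

It follows that, up to a null set, $K\triangle S_0$ lies in a nonrandom set $U(s)$ whose distance from $\partial S_0$ tends to zero with $s$. This set is covered by the prisms

$$
\{x+ye_F:x\in B_i,\ -Csw(x)\le y\le0\},\qquad\{x+ye_F:x\in F^{Cs},\ 0\le y\le Cs\},
$$

where $F^{Cs}$ is taken within the hyperplane of $F$. The first kind has volume $Cs|B_i|^{p/(p+1)}$. Therefore $H(U(s))\le Cs^\theta$.

Let $U_L(s)$ be what remains of $U(s)$ after removing the parts of these prisms over the sets $F_L$. The set $F^{Cs}\setminus F_L$ is covered by $k$ strips of width $C(2^{-L}+s)$. So there are $\varepsilon_L\to0$ such that, for $s$ small depending on $L$,

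$$
H(U_L(s))\le\varepsilon_Ls^\theta,\qquad|U_L(s)|\le\varepsilon_Ls.\tag{A.10}
$$

**Step 2: the variational problem.** The symmetry and cone arguments of Step 1 also show that a concave $v$ on $F^\circ$ satisfies

$$
-C\|v\|_{p+1}\,w\le v\le C\|v\|_{p+1}\quad\text{a.e.}
$$

For $R>0$, let $\mathcal C_L$ be the class of concave functions on the interior of $F_{L+1}$ with $-Rw\le v\le R$ a.e. Their restrictions to $F_L$ form a compact set in the uniform norm. Let $J_{F,L}$ denote $J_F$ with both integrals restricted to $F_L$.

The inequality $\operatorname{as}(K)\le C|K|^\theta$ gives $\operatorname{as}(v,B_i)\le C(R|B_i|^{p/(p+1)})^\theta$ for these functions, and these bounds are summable in $i$. Combine this with upper semicontinuity on each fixed $F_{L_0}$, and apply Fatou's lemma to the second integral. We find that every sequence $v_L\in\mathcal C_L$ has a subsequence converging locally uniformly to a concave $v$, along which

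$$
\limsup J_{F,L}(v_L)\le J_F(v).\tag{A.11}
$$

The same bounds give $J_F(v)\le C\|v\|_{p+1}^\theta-c\|v\|_{p+1}^{p+1}$. So maximizing sequences are bounded in $L^{p+1}$, and (A.11) produces a maximizer $v_F$.

The map $G\mapsto(\det G)^{1/(d+1)}$ is concave on nonnegative definite $D\times D$ matrices, and $|v|^{p+1}$ is strictly convex. Hence $v_F$ is unique. It is not zero, because $J_F(-\varepsilon|x|^2)>0$ for small $\varepsilon$.

By (A.11), $\limsup_L\sup_{\mathcal C_L}J_{F,L}\le J_F(v_F)$. For any $L_0$ and $\varepsilon>0$, this inequality becomes strict when $\mathcal C_L$ is replaced by

$$
\mathcal C_L'=\Big\{v\in\mathcal C_L:\sup_{F_{L_0}}|v-v_F|\ge\varepsilon\Big\}.
$$

**Step 3: tightness.** By Step 1 and Lemma 1(b), the noise $W_n-R_n$ on $U(s)$ has expected norm at most $C(ns)^\theta$. For $s$ bounded below, the whole cube gives the same bound. Markov's inequality gives

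$$
P\{2^{j-1}s_n<\Lambda(\hat S_n)^{1/(p+1)}\le2^js_n\}\le C2^{-j(p+1-\theta)}.
$$

So $\Lambda(\hat S_n)=O_P(s_n^{p+1})$.

We may therefore fix $R'$ and work on the event $\Lambda(\hat S_n)\le(R's_n)^{p+1}$, whose probability is arbitrarily close to one. On this event $\hat v_F\in\mathcal C_L$, with $R=CR'$, for each $L$ and all large $n$. By Lemma 1(b), $\|R_n\|_{U(R's_n)}=o_P(m^\theta)$.

**Step 4: upper bound.** Put $\Delta_n(K)=m^{-\theta}n\{\mathbb M_n(S_0)-\mathbb M_n(K)\}$, which $\hat S_n$ maximizes.

Over $F_L$, stretch the normal coordinate by $1/s_n$. This turns $W_n$ into a copy of $W_m$. By dominated convergence, the contribution of this region to $\Lambda/s_n^{p+1}$ tends to

$$
\frac{h'(0)}{p+1}\int_{F_L}a|v|^{p+1},
$$

uniformly over $v\in\mathcal C_L$. The rest of $\Lambda$ is nonnegative.

Apply Theorem 1(a) to the bodies $\{(x,y):x\in F_L,\ -R_L\le y\le v(x)\}$, with $R_L$ a large constant. Their affine surface area is $\operatorname{as}(v,F_L)$. We obtain

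$$
\Delta_n(\hat S_n)\le\sum_F\sup_{\mathcal C_L}J_{F,L}+2m^{-\theta}\|W_n\|_{U_L(R's_n)}+o_P(1).\tag{A.12}
$$

On the event $\hat v_F\in\mathcal C_L'$, the supremum for that facet may be taken over $\mathcal C_L'$. By (A.10), the middle term has mean at most $C_{R'}\varepsilon_L$.

**Step 5: lower bound.** Let $v_F^L$ be the infimum of the supporting affine functions of $v_F$ at points of $F_L$. It is concave and Lipschitz on the hyperplane of $F$. It equals $v_F$ on $F_L$ and decreases to $v_F$ on $F^\circ$ as $L\to\infty$.

Apply Lemma 3 at intensity $m$ to $-v_F^L$ on the interior of $F_L$. This gives a random concave perturbation $\tilde v_F$ of $v_F^L$. Define

$$
K_n=\bigcap_F\{x+ye_F:\ y\le s_n\tilde v_F(x)\},
$$

where $x$ ranges over the hyperplane of $F$.

Apart from a set of volume $O(s_n^2)$ near the lower-dimensional faces, $K_n\triangle S_0$ consists of the regions between each $F$ and the graph of $s_n\tilde v_F$. The set $K_n$ is random only over the sets $F_L$, and the nonrandom part contributes $O_P(\sqrt m)$ to $W_n$. The term $R_n$ is negligible as in Step 3. Hence

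$$
\Delta_n(\hat S_n)\ge\Delta_n(K_n)\ge\sum_F\Big\{c_*\operatorname{as}(v_F,F_L)-\frac{h'(0)}{p+1}\int_Fa|v_F^L|^{p+1}\Big\}-o_P(1).
$$

As $L\to\infty$, the sum tends to $\sum_FJ_F(v_F)$ by monotone and dominated convergence.

Compare this with (A.12), letting $n\to\infty$ and then $L\to\infty$. The strict inequality at the end of Step 2 shows that $P\{\sup_{F_{L_0}}|\hat v_F-v_F|\ge\varepsilon\}\to0$.

Finally, by (A.10), $s_n^{-1}|\hat S_n\triangle S_0|$ differs from $\sum_F\int_{F_L}|\hat v_F|$ by at most $R'\varepsilon_L$ on the event of Step 3. This gives the limit of the volume. □
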